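\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\frgl}{\mathfrak{gl}}
\newcommand{\frsl}{\mathfrak{sl}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\caO}{\mathcal{O}}
\newcommand{\caG}{\mathcal{G}}
\newcommand{\eps}{\epsilon}
\newcommand{\vf}{\varphi}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\PSPACE}{\mathrm{PSPACE}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\PsP}{\mathrm{P}^{\#\mathrm{P}}}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
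\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Homomorphisms between generalized Verma modules]{The existence of homomorphisms between generalized Verma modules is PSPACE-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The BGG-Verma Theorem decides by a chain of reflections whether there is a nonzero homomorphism between two Verma modules. We prove that the same question for generalized Verma modules is PSPACE-complete in each classical series, already at the trivial infinitesimal character. Hence it has no answer of BGG-Verma type unless $\NP=\PSPACE$, and Kazhdan-Lusztig polynomials do not decide it in polynomial time unless $\PsP=\PSPACE$. The reason is an unconditional universality theorem: singular vectors in scalar generalized Verma modules of $\frgl(2\ell)$ count the connected components of the solution sets of arbitrary 3-CNF formulas. Every natural number is the dimension of such a Hom space, and the largest dimension grows at least exponentially with the number of simple factors of the Levi subalgebra. The proofs rest on a calculus of chord diagrams for the Yangian of $\frgl(2)$.
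\end{abstract}

\maketitle

\section{Introduction}

Homomorphisms between Verma modules of a complex semisimple Lie algebra $\frg$ are completely understood. By the work of Verma \cite{V} and of Bernstein, Gelfand and Gelfand \cite{BGG}, each Hom space has dimension at most one, and it is nonzero exactly when the two highest weights are strongly linked. Now let $\frp$ be a parabolic subalgebra, and let $M_\frp(\lambda)$ be the module induced from the finite dimensional simple $\frp$-module of highest weight $\lambda$. The problem of determining
\begin{equation}\label{hom}
\Hom_\frg(M_\frp(\mu),M_\frp(\lambda))
\end{equation}
goes back to Lepowsky \cite{L}. This is the space of singular vectors of weight $\mu$ in $M_\frp(\lambda)$. It is also the space of invariant differential operators between two irreducible homogeneous bundles on a flag manifold \cite{CS}, which makes its determination a basic unsolved problem of parabolic geometry \cite{CSS}. Xiao \cite{X} reproved the BGG-Verma Theorem by solving the differential equations for singular vectors, and pointed to (\ref{hom}) as a further goal of that approach.

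Many special cases are known. Boe \cite{Bo} decided when the standard map, which comes from a map of Verma modules, is zero. The Hermitian symmetric pairs were treated in \cite{BES} and the multiplicity free categories in \cite{BC}. For two scalar modules, Matumoto settled the maximal parabolic subalgebras \cite{M1} and all parabolic subalgebras of $\frgl(n)$ \cite{M2}. All these answers are combinatorial rules, and one would like such a rule in general. Hom spaces of dimension two have long been known to exist \cite{I,IS}, but this alone does not exclude a rule.

We show that a general rule would have to decide every problem solvable in polynomial space. Let $W$ be the Weyl group, acting by $w\cdot\lambda=w(\lambda+\rho)-\rho$, and let $W^\frp$ be the set of $w\in W$ for which $M_\frp(w\cdot0)$ is defined. Let $\frp_\ell\subset\frgl(2\ell)$ consist of the block upper triangular matrices with $\ell$ blocks of size two. Put
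\[
m(w):=\dim\Hom_{\frgl(2\ell)}(M_{\frp_\ell}(w\cdot0),M_{\frp_\ell}(0))\qquad(w\in W^{\frp_\ell}\subset S_{2\ell}).
\]
These numbers count invariant differential operators acting on functions on the manifold of complete flags in $\mathbb H^\ell$.

A {\it 3-CNF formula} $\vf$ is a conjunction of clauses, each a disjunction of at most three literals (variables or their negations). Its satisfying assignments form a graph $\Sol(\vf)$, in which two assignments are adjacent if they differ in one variable.

\smallskip
\noindent{\bf Theorem A.} (Theorem \ref{thmA}) {\it
From a 3-CNF formula $\vf$ with $k\geq1$ clauses and one of its variables $z$, one can compute in polynomial time an integer $\ell=O(k^2)$ and $w\in W^{\frp_\ell}$ such that $m(w)$ is the number of connected components of $\Sol(\vf)$ on which $z$ is identically $0$.}
\smallskip

This determines the exact complexity of Lepowsky's problem for integral weights. The input consists of a Cartan matrix, a set of simple roots, and the coordinates of $\lambda$ and $\mu$ written in unary.

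\smallskip
\noindent{\bf Theorem B.} (Theorem \ref{thmB}) {\it
Deciding whether $(\ref{hom})$ is nonzero is $\PSPACE$-complete. This remains true within each of the series $A$, $B$, $C$, $D$, with $\lambda=0$, $\mu\in W\cdot0$, and all simple factors of the Levi subalgebra isomorphic to $\frsl(2)$.}
\smallskip

A strong linkage is a short certificate for the existence of a homomorphism. By Theorem B, generalized Verma modules admit no such certificates, of any form, unless $\NP=\PSPACE$. Moreover, the problem cannot be reduced in polynomial time to the computation of Kazhdan-Lusztig polynomials unless $\PsP=\PSPACE$ (Corollary \ref{nocrit}). The next result needs no hypothesis from complexity theory.

\smallskip
\noindent{\bf Theorem C.} (Theorem \ref{thmC}) {\it
Every natural number equals $m(w)$ for some $\ell$ and $w$. If $\frg$ is simple and the Levi subalgebra of $\frp$ has $r$ simple factors, then there are $x,y\in W^\frp$ with
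\[
\dim\Hom_\frg(M_\frp(x\cdot0),M_\frp(y\cdot0))\geq2^{\lfloor(r-1)/6\rfloor}.
\]}

Our hard instances have a nonscalar source and many Levi factors. They say nothing about maps between two scalar modules, and we leave open the complexity when the number of Levi factors is bounded.

We use two known tools. The Whittaker functor of Brundan and Kleshchev \cite{BK1,BK2}, together with a theorem of Stroppel \cite{St}, expresses $m(w)$ through a tensor product of evaluation modules of the Yangian of $\frgl(2)$. The exact sequences of Chari and Pressley \cite{CP} then behave like the Kauffman skein relation for a diagram of chords. The closest earlier work on this side is that of Grigorev and Mukhin \cite{GM}, who studied trivial submodules in products of two-dimensional evaluation modules of quantum affine $\frsl(2)$ by means of arc configurations. Repeated evaluation parameters, which they allow, would correspond here to singular infinitesimal characters. For Specht modules in positive characteristic, large Hom spaces were found by Dodge \cite{D}. On the Boolean side, we use the graph from Karp's reduction of satisfiability to cliques \cite{K}. Connectivity of $\Sol(\vf)$ was proved $\PSPACE$-complete in \cite{GKMP}, and we prove directly the variant that we need. The new ingredient is a family of left exact functors which impose clauses on a module, at the cost of a bounded number of tensor factors per clause.

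The paper is organized as follows. Section 2 passes from singular vectors to chord diagrams. Section 3 introduces modules whose composition factors form a Boolean lattice, and states the key Lemma \ref{key}. Theorem A is proved in Section 4, and Theorems B and C in Section 5. Section 6 contains the proof of Lemma \ref{key}.

\section{Generalized Verma modules and chord diagrams}

In this section we describe a way of building Yangian modules whose Hom spaces have dimensions of the form $m(w)$.

\subsection{Generalized Verma modules}
We follow \cite[Chapter 9]{H}, and $\bbN$ contains $0$. Let $\Delta$ be the set of simple roots, with Chevalley generators $e_\alpha,f_\alpha$, and let $I\subset\Delta$ correspond to $\frp$. If $F$ is the free associative algebra on the $f_\alpha$, then
\begin{equation}\label{pres}
M_\frp(\lambda)=F/\mathcal R,\qquad
\mathcal R=(\text{Serre relations})+\sum_{\alpha\in I}Ff_\alpha^{\langle\lambda,\alpha^\vee\rangle+1}.
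\end{equation}

\begin{lemma}\label{levi}
Let $\frg'$ be the Levi subalgebra with simple roots $\Delta'\subset\Delta$ and Weyl group $W'$, and let $\frp'=\frp\cap\frg'$. If $x,y\in(W')^{\frp'}$, then $x,y\in W^\frp$ and
\[
\Hom_\frg(M_\frp(x\cdot0),M_\frp(y\cdot0))\simeq\Hom_{\frg'}(M_{\frp'}(x\cdot0),M_{\frp'}(y\cdot0)).
\]
\end{lemma}
\begin{proof}
The weights $x\cdot0$ and $y\cdot0$ lie in $-\bbN\Delta'$, so they are nonnegative on $\alpha^\vee$ for $\alpha\in\Delta\setminus\Delta'$. By (\ref{pres}), the weight spaces of $M_\frp(y\cdot0)$ with weights in $\mathbb Z\Delta'$ add up to $M_{\frp'}(y\cdot0)$. They are killed by $e_\alpha$ for $\alpha\in\Delta\setminus\Delta'$. So both sides are the same space of singular vectors.
\end{proof}

\subsection{Evaluation modules}
The Yangian $Y$ of $\frgl(2)$ is generated by the coefficients of a $2\times2$ matrix $t(u)=1+O(u^{-1})$, subject to
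\begin{equation}\label{rtt}
(u-v-P)\,t_1(u)\,t_2(v)=t_2(v)\,t_1(u)\,(u-v-P),
\end{equation}
where $P$ is the flip of $\bbC^2\otimes\bbC^2$ (see \cite{Mo}). It is a Hopf algebra with coproduct $t_{ij}\mapsto\sum_kt_{ik}\otimes t_{kj}$. All $Y$-modules below are finite dimensional, and we write $MN$ for $M\otimes N$. A {\it module of level $k$} is one on which $T(u):=u^kt(u)$ acts as a polynomial in $u$. The level is part of the data, and levels add in tensor products.

For integers $a<b$, let $[a,b]=[b,a]$ be the simple $\frgl(2)$-module of highest weight $(b,a+1)$, made into a module of level one by $T_{ij}(u)=u\delta_{ij}+e_{ij}$. We call it a {\it chord}, with left end $a$ and right end $b$. The chord $\eps_p:=[p,p+1]$ is one-dimensional, with $T(u)=u+p+1$. It commutes with every module and can be cancelled from tensor products. Two chords {\it cross} if they are $[a,b]$ and $[c,d]$ with $a<c<b<d$. We use the following facts, see \cite{CP} and \cite[\S3.3]{Mo}.
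\begin{itemize}
\item[(Y1)] A product of pairwise noncrossing chords $[a_i,b_i]$, $a_i<b_i$, is simple and does not depend on the order of the factors. On its highest vector, $T_{11}(u)=\prod(u+b_i)$ and $T_{22}(u)=\prod(u+a_i+1)$. In particular, the module determines the multiset of left ends.
\item[(Y2)] For $a<c<b<d$ there are nonsplit exact sequences
\begin{gather*}
0\to[a,c][b,d]\to[a,b][c,d]\to[a,d][c,b]\to0,\\
0\to[a,d][c,b]\to[c,d][a,b]\to[a,c][b,d]\to0.
\end{gather*}
\end{itemize}
The results of \cite{CP} are stated for $\frsl(2)$. They carry over because the quantum determinant of $T(u)$ is multiplicative and acts on $[a,b]$ by $(u+a)(u+b)$.

A {\it diagram} on a finite set $E$ of integers is a product of chords in which the ends are exactly the elements of $E$, each occurring once. Neighbouring factors that do not cross may be interchanged. By (Y1) and (Y2), the composition factors of a diagram do not depend on the order of its chords. They are noncrossing diagrams on $E$, found by repeatedly replacing a crossing pair by its two {\it smoothings}, the outer terms in (Y2). Different noncrossing matchings of $E$ have different sets of left ends, so they give nonisomorphic simple modules.

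Replacing $T(u)$ by $T(u+1)$ gives a tensor equivalence $M\mapsto M^+$ with $[a,b]^+=[a+1,b+1]$. Let $M^*$ be the dual module, so that $\Hom_Y(N,MM')=\Hom_Y(M^*N,M')$. We have $\eps_a\eps_b\subset[a,b][a,b]^+$, by (Y2) if $b>a+1$ and trivially if $b=a+1$. Hence $[a,b]^*\eps_a\eps_b\simeq[a,b]^+$. For a subquotient $M$ of a diagram on $E$, define $M^\vee$ by
\[
(M^\vee)^+=M^*\eps_E,\qquad\text{where }\eps_E:=\prod_{p\in E}\eps_p.
\]
Then $\vee$ is exact, contravariant and fully faithful. It reverses the order of the chords in a diagram, and so it fixes noncrossing diagrams. For every diagram $D$ on $E$,
\begin{equation}\label{adj}
\Hom_Y(M^\vee,D)\simeq\Hom_Y(\eps_E,MD^+).
\end{equation}

For $\frgl(2\ell)$ take $\rho=(2\ell-1,\ldots,1,0)$. Then $w\in W^{\frp_\ell}$ if and only if $w\rho=(b_1,a_1,\ldots,b_\ell,a_\ell)$ with $a_i<b_i$ for all $i$. Put
\[
D_w:=[a_\ell,b_\ell]\cdots[a_1,b_1].
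\]
Every diagram on $\{0,1,\ldots,2\ell-1\}$ is of this form.

\begin{prop}\label{bridge}
We have $m(w)=\dim\Hom_Y(\eps_0\eps_2\cdots\eps_{2\ell-2},D_w)$.
\end{prop}
\begin{proof}
The finite $W$-algebra of $\frgl(2\ell)$ for the Jordan type $(\ell,\ell)$ is a quotient of $Y$. The Whittaker functor $\mathbb V$ is an exact functor from the parabolic category $\caO$ of $\frp_\ell$ to the finite dimensional modules over this algebra. It sends a generalized Verma module to the tensor product of the evaluation modules given by the blocks of its shifted highest weight \cite[Chapter 3 and \S8.5]{BK1}. After twisting the principal block by the character $(2\ell-1)\operatorname{tr}$, this reads
\[
\mathbb V M_{\frp_\ell}(w\cdot0)\simeq[a_1,b_1]\cdots[a_\ell,b_\ell]=D_w^\vee.
\]
The functor $\mathbb V$ is fully faithful on projective objects. This is \cite[Theorem 10.1]{St}, combined with \cite[Theorem A and the diagram following Theorem B]{BK2}.

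The module $M_{\frp_\ell}(0)$ is projective because $0$ is dominant. A projective presentation of $N$ now shows that $\Hom(N,M_{\frp_\ell}(0))\simeq\Hom_Y(\mathbb VN,\mathbb VM_{\frp_\ell}(0))$ for every $N$ in the block. Thus $m(w)=\dim\Hom_Y(D_w^\vee,D_1^\vee)=\dim\Hom_Y(D_1,D_w)$, and $D_1=\eps_0\eps_2\cdots\eps_{2\ell-2}$.
\end{proof}

\begin{example}
For $\ell=2$, we get $m(w)=1$ when $w\rho$ is $(3,2,1,0)$, $(3,1,2,0)$ or $(1,0,3,2)$, and $m(w)=0$ otherwise. These are the conformally invariant operators on functions on $S^4$: the identity, the exterior derivative and the Paneitz operator.
\end{example}

\subsection{Contractions}
For a module $M$ of level $k\geq1$, consider the common kernel of the four operators $T_{ij}(-p-1)$. It is a submodule, as one sees from (\ref{rtt}) with $u=-p-1$ and $v$ generic. On it $T(u)$ is divisible by $u+p+1$. So it has the form $\eps_p\,\gamma_p(M)$ for a module $\gamma_p(M)$ of level $k-1$. The functor $\gamma_p$ is left exact, and for $N$ of level $k-1$,
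\begin{equation}\label{adj2}
\Hom_Y(\eps_pN,M)=\Hom_Y(N,\gamma_pM).
\end{equation}
We also define left exact functors
\[
\sZ_{p,q}M:=\gamma_p(M\,[p+1,q]).
\]

\begin{lemma}\label{move}
Let $A$ and $B$ be products of chords with no end in $\{p,p+1\}$.
\begin{itemize}
\item[(i)] $\gamma_p(AMB)\simeq A\,\gamma_p(M)\,B$ for every $M$.
\item[(ii)] Let $b,q\notin\{p,p+1\}$ be distinct, and suppose that no chord of $B$ crosses $[p+1,q]$. Then
\[
\sZ_{p,q}(A[p,b]B)\simeq\begin{cases}A[q,b]B&\text{if $[p,b]$ crosses $[p+1,q]$},\\0&\text{otherwise}.\end{cases}
\]
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $V=[a,b]$ with $a,b\notin\{p,p+1\}$. On $\bbC^2\otimes V$, the matrix $(e_{ij})$ has its eigenvalues in $\{a+1,b+1\}$, and the transposed matrix $(e_{ji})$ has its eigenvalues in $\{a,b\}$. So $T_V(-p-1)$ and $T^t_V(-p-1)$ are invertible. Since $T_{VM}=T_VT_M$ and $T^t_{MV}=T^t_VT^t_M$, the common kernel in $VM$ or $MV$ is that of the entries of $T_M(-p-1)$.

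(ii) Move $[p+1,q]$ past $B$ and use (i). It remains to compute $\gamma_p([p,b][p+1,q])$. Suppose that $\gamma_pL\neq0$ for a noncrossing diagram $L$. Then $T(-p-1)$ vanishes on $L$. By (Y1), $p$ is a left end and $p+1$ is a right end, so $\eps_p$ is a chord of $L$. This settles the case of no crossing. If the two chords cross, then $p<b<q$, or $q<p<b$, or $b<q<p$. In each case (Y2) gives the submodule $\eps_p[b,q]$, with a simple quotient that does not have the chord $\eps_p$.
\end{proof}

\begin{definition}
A {\it construction} starts with the trivial module and no points, and performs a sequence of {\it steps}. A step tensors the module on the right with one chord. Each end of this chord is either a new even integer, which becomes a {\it live point}, or is $p+1$ for a live point $p$. In the second case the step then applies $\gamma_p$, and $p$ ceases to be live.
\end{definition}

For example, $\sZ_{p,q}$ is a step if $p$ is live and $q$ is new.

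\begin{prop}\label{realize}
Suppose that the points of a construction are $0,2,\ldots,2\ell-2$, and that its result $M$ is a subquotient of a diagram on the final set $E$ of live points. Let $B$ be the product of the chords used, in their order, and let $D$ be a diagram on $E$. Then $BD^+=D_w$ for some $w\in W^{\frp_\ell}$, and
\[
m(w)=\dim\Hom_Y(M^\vee,D).
\]
\end{prop}
\begin{proof}
Each point $p$ is an end exactly once in $B$, and $p+1$ is an end exactly once in $BD^+$. So $BD^+$ is a diagram on $\{0,\ldots,2\ell-1\}$. By Lemma \ref{move}(i), applying to it the functors $\gamma_p$ of the construction, in their order, gives $MD^+$. Now use Proposition \ref{bridge}, (\ref{adj2}) and (\ref{adj}).
\end{proof}

All arguments below depend only on the relative order of the points. When describing a construction we may therefore insert new points in any gap, and number all points as $0,2,4,\ldots$ at the end. Diagrams that differ by an order preserving bijection of their ends get the same name.

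\section{Yangian modules and Boolean lattices}

In this section we study diagrams whose composition factors are indexed by $\{0,1\}^n$.

\subsection{Operations on clusters}
A {\it cluster} is a set of $2h$ consecutive live points $p_1<\cdots<p_{2h}$. We abbreviate $[p_i,p_j]$ to $[ij]$. Consider diagrams $AD$, where $D$ is a diagram on the cluster and $A$ is a diagram on the other live points. The factors $A$ and $D$ commute. By Lemma \ref{move}(i), the following operations leave $A$ unchanged.

\smallskip
{\it Rotation.} Let $\sR:=\sZ_{p_1,q}$, with $q$ a new point just after $p_{2h}$. The only chord of $D$ that crosses $[p_1+1,q]$ is the one ending at $p_1$. So $\sR$ moves that end to $q$. In other words, it subtracts $1$ from all labels modulo $2h$ and keeps the order of the factors. We write $\sR^{-1}$ for $\sR^{2h-1}$, which adds $1$ to all labels.

\smallskip
{\it Displacement.} Let $q_1<\cdots<q_{2h}$ be new points in one gap outside the cluster. Apply $\sZ_{p_1,q_1},\ldots,\sZ_{p_{2h},q_{2h}}$ in turn. At stage $i$, the chord $[p_i+1,q_i]$ separates $p_i$ from all other current ends of $D$. So this moves $D$ to the points $q_i$.

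\smallskip
{\it Join.} Let $D_1$ and $D_2$ be diagrams on adjacent clusters, with $D_1$ on the left. Write $D_1=A_1[b,s]B_1$ and $D_2=A_2[p',b']B_2$, where $s$ is the last point of the first cluster and $p'$ is the first point of the second. Put
\[
D_1\#D_2:=A_1A_2[b,b']B_1B_2.
\]
This diagram is produced by steps that do not depend on $D_1$ and $D_2$. First apply $\sR^{-1}$ to the first cluster, so that $s$ is replaced by a first point $p$. Then tensor with $[p+1,p'+1]$ and apply $\gamma_p$. By Lemma \ref{move}(ii) we get
\[
D_2A_1[b,p'+1]B_1\simeq A_1A_2[p',b'][p'+1,b]B_1B_2,
\]
and $\gamma_{p'}$ turns this into $D_1\#D_2$. We regard its ends as one cluster.

\subsection{Cubes}
In a multiplicity free module, a submodule is determined by its set of composition factors. So is a subquotient, up to isomorphism.

\begin{lemma}\label{transport}
Let $J$ and $J'$ be multiplicity free modules whose composition factors $L_x$ and $L'_x$ are labelled by the same set. Let $\sF$ be a left exact functor with $\sF J\simeq J'$ and $\sF L_x\simeq L'_x$ for all $x$. Then $\sF$ takes each submodule, quotient or subquotient of $J$ to one of $J'$ with the same labels.
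\end{lemma}
\begin{proof}
For a subquotient $N$ of $J$, the length of $\sF N$ is at most that of $N$. If equality holds for $N$ and $N'\subset N$, then it holds for $N'$ and $N/N'$, and $\sF(N/N')=\sF N/\sF N'$. Equality holds for $J$.
\end{proof}

On four points put
\[
Q:=[24][13],\qquad Q_0:=[14][23],\qquad Q_1:=[12][34].
\]
By (Y2), $Q$ has socle $Q_0$ and simple quotient $Q_1$. The diagram $\bar Q:=\sR Q=[13][24]$ has socle $\bar Q_0:=Q_1$ and simple quotient $\bar Q_1:=Q_0$, and $\sR\bar Q=Q$.

\begin{definition}
A {\it cube} of dimension $n$ is a diagram $J$ obtained from $n$ copies of $Q$ on disjoint clusters by rotating, displacing and joining clusters. For $x\in\{0,1,*\}^n$, let $J_x$ be obtained by the same operations from $Q_{x_1},\ldots,Q_{x_n}$, where $Q_*:=Q$.
\end{definition}

We order $\{0,1\}^n$ coordinatewise, and call two elements adjacent if they differ in one coordinate.

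\begin{lemma}\label{cube}
The composition factors of a cube $J$ are the pairwise nonisomorphic modules $J_x$, $x\in\{0,1\}^n$, each occurring once. The label sets of its submodules are exactly the lower sets.
\end{lemma}
\begin{proof}
The three operations are injective on matchings, neither create nor destroy crossings, and commute with smoothing. This gives the first assertion, and shows that Lemma \ref{transport} applies to them. For a product of copies of $Q$, each set $\{y\mid y\leq x\}$ labels a submodule, hence so does each lower set. Also $J_x$ is a subquotient whenever $x$ has a single $*$. By Lemma \ref{transport}, both statements hold for all cubes.

It remains to show that such a $J_x$ does not split, for then a submodule with a label $y$ has every label covered by $y$. We have $J_x\simeq NL$, where $N$ is a crossing pair of chords and the chords of $L$ cross nothing. Suppose that $NL\simeq N_0L\oplus N_1L$, with $N_0,N_1$ the smoothings of $N$. For a chord $[a,b]$ of $L$ with $a<b$, the additive functor $\sZ_{a,b+1}$ replaces it by $\eps_b$ in all three terms. Removing the chords of $L$ in this way gives $N\simeq N_0\oplus N_1$, contrary to (Y2).
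\end{proof}

Call $V\subset\{0,1\}^n$ {\it convex} if it is the intersection of a lower set and an upper set. We write $J(V)$ for the subquotient of $J$ with label set $V$. Rotations, displacements and joins take $J(V)$ to the subquotient of the new cube with label set $V$.

\begin{lemma}\label{count}
Let $S$ be a lower set and $V$ a convex set. Then $\dim\Hom_Y(J(S),J(V))$ is the number of connected components of $S\cap V$ that are upper sets in $S$.
\end{lemma}
\begin{proof}
Let $\Omega_1,\ldots,\Omega_d$ be these components, and let $\Omega$ be their union. Every component of $S\cap V$ is a lower set in $V$. Hence $J(\Omega)=\bigoplus J(\Omega_i)$ is a quotient of $J(S)$ and a submodule of $J(V)$.

The label set of the image of a homomorphism is upper in $S$ and lower in $V$. It is therefore a union of components of $S\cap V$, each of them upper in $S$. So the Hom space equals $\operatorname{End}_YJ(\Omega)=\bigoplus\operatorname{End}_YJ(\Omega_i)$. The kernel and the image of an endomorphism of $J(\Omega_i)$ have complementary label sets, both lower in $\Omega_i$. As $\Omega_i$ is connected, one of them is empty. Thus $\operatorname{End}_YJ(\Omega_i)$ is a division algebra, and it equals $\bbC$.
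\end{proof}

\subsection{Clauses}
Put
\begin{gather*}
H_2:=Q\#Q=[46][25][13],\qquad H_3:=H_2\#Q=[68][47][25][13],\\
C:=[16][47][25][38].
\end{gather*}
A noncrossing diagram is {\it closed} on a cluster if it has the chord joining the first and last points of that cluster. The only closed composition factor of $H_2$ or $H_3$ is the socle, in which all coordinates are $0$. The next lemma imposes clauses with two and three variables. We postpone its proof to Section 6.

\begin{lemma}\label{key}
\begin{itemize}
\item[(i)] Let $J=AQQ$ be a cube in which two copies of $Q$, with coordinates $i$ and $j$, occupy adjacent clusters. There is a fixed sequence of steps on these two clusters which, for every upper set $U$, takes $J(U)$ to $J(U')$, where
\[
U'=\{x\in U\mid x_i=1\text{ or }x_j=1\}.
\]
\item[(ii)] On any cluster of eight points there is an embedding $H_3/\operatorname{soc}H_3\to C$, and all composition factors of its cokernel are closed. If $A$ is a diagram on the other points, then no simple submodule of $AC$ is closed on this cluster.
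\end{itemize}
\end{lemma}

\section{Singular vectors and Boolean formulas}

In this section we prove the universality theorem and extend it to graphs described by circuits.

\subsection{Solution graphs}
Clauses containing both a variable and its negation can be discarded, and we always do so. Then two adjacent solutions of a formula have a common true literal in each clause. Otherwise the clause would contain both literals of the variable in which they differ.

\begin{theorem}\label{thmA}
From a 3-CNF formula $\vf$ with $k\geq1$ clauses and one of its variables $z$, one can compute in polynomial time an integer $\ell=O(k^2)$ and $w\in W^{\frp_\ell}$ such that $m(w)$ is the number of connected components of $\Sol(\vf)$ on which $z$ is identically $0$.
\end{theorem}
\begin{proof}
Repeat literals so that each clause has exactly three. Form a graph on $\{0,1,\ldots,3k\}$ as follows. The vertex $0$ carries the literal $z$, and the triple $\{3j-2,3j-1,3j\}$ carries the literals of the $j$th clause. Two vertices are joined if their literals are negations of each other. We identify subsets of vertices with elements of $\{0,1\}^{3k+1}$. Let $S$ be the lower set of independent subsets. Let $V$ be the convex set of subsets that omit $0$ and meet every triple.

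(1) {\it The construction.} Start with $3k+1$ copies of $Q$, one for each vertex. For each edge in turn, displace its two clusters next to each other and apply Lemma \ref{key}(i). The result is the quotient of the cube labelled by the set $U$ of subsets meeting every edge. Displace the clusters into the order $0,1,\ldots,3k$, rotate each once, and join the three clusters of each triple. Since $(\bar Q\#\bar Q)\#\bar Q=[13][25][47][68]=H_3^\vee$, we obtain
\[
M=\bar J(U),\qquad\bar J:=\bar Q\,H_3^\vee\cdots H_3^\vee.
\]
This takes $O(k^2)$ steps. Put $J:=\bar J^\vee\simeq Q\,H_3\cdots H_3$. The factor of $\bar J$ labelled by a subset is the factor of $J$ labelled by its complement. The complements of the members of $U$ are the independent subsets. Hence $M^\vee\simeq J(S)$. Proposition \ref{realize} now gives $w$, in polynomial time, with
\[
m(w)=\dim\Hom_Y(J(S),D),\qquad D:=Q_0\,C\cdots C.
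\]

(2) {\it The target.} Tensoring the embeddings of Lemma \ref{key}(ii), we get $J(V)\subset D$. Every composition factor of $D/J(V)$ is closed on at least one of the $k$ clusters of size eight. Let $f:J(S)\to D$ be a homomorphism. The factors of $J(S)$ that are closed on the $j$th of these clusters are labelled by the subsets missing the $j$th triple. So they form a submodule. By Lemma \ref{key}(ii), its image has no simple submodule, and is therefore zero. Thus no factor of the image of $f$ is closed on any of the $k$ clusters, and the image lies in $J(V)$. By Lemma \ref{count}, $m(w)$ is the number of components of $S\cap V$ that are upper sets in $S$.

(3) {\it The components.} For $x\in S\cap V$, the assignments that make all literals of $x$ true form a nonempty subcube $\sigma(x)$ of $\Sol(\vf)$. If $x\leq y$, then $\sigma(y)\subset\sigma(x)$. Hence $\sigma$ induces a map from components of $S\cap V$ to components of $\Sol(\vf)$.

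Conversely, for a solution $s$, let $x(s)\in S\cap V$ be the set of nonzero vertices whose literals are true in $s$. Comparable elements of $S\cap V$ lie in the same component. If $s$ and $s'$ are adjacent, then $x(s)\cap x(s')\in S\cap V$, so $x(s)$ and $x(s')$ lie in the same component. We have $s\in\sigma(x(s))$, and $s\in\sigma(x)$ implies $x\leq x(s)$. So the two maps on components are inverse bijections.

Finally, a component of $S\cap V$ fails to be upper in $S$ exactly when it contains some $x$ with $x\cup\{0\}\in S$. This says that some assignment in $\sigma(x)$ has $z=1$. The sets $\sigma(x)$ cover the corresponding component of $\Sol(\vf)$, and the theorem follows.
\end{proof}

\subsection{Graphs described by circuits}
Circuits are Boolean, with gates of fan-in at most two.

\begin{prop}\label{circuit}
Let $\caG$ be a graph with vertex set $\{0,1\}^n$, given by a circuit that computes adjacency. From the circuit one can compute in polynomial time $\ell$ and $w\in W^{\frp_\ell}$ such that $\caG$ has exactly $m(w)+1$ connected components.
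\end{prop}
\begin{proof}
We may assume that every vertex is adjacent to itself. Take strings of variables $u,u',v,v'$ of length $n$, a string $g$ with one variable for each gate, and variables $a,b,z$. Impose the conditions
\begin{gather*}
a\vee b,\qquad a\Rightarrow(u=u'),\qquad b\Rightarrow(v=v'),\qquad z\Rightarrow(a\text{ and }u=0),\\
(a\wedge b)\Rightarrow(\text{$g$ lists the gate values on input $(u,v)$, and the output is $1$}).
\end{gather*}
They are expressed by polynomially many clauses of at most five literals.

Setting $z=0$ preserves solutions, so we may count components among the solutions with $z=0$. These are partitioned into the subcubes
\[
A_c=\{a=1,\,b=0,\,u=u'=c\},\qquad B_d=\{a=0,\,b=1,\,v=v'=d\},
\]
and one point $E_{cd}$, with $a=b=1$, for each adjacent pair $(c,d)$. The point $E_{cd}$ has a neighbour in $A_c$ and one in $B_d$. There are no other edges between different parts, since the parts then differ in at least two variables. As $E_{cc}$ connects $A_c$ to $B_c$, the components correspond to those of $\caG$. The value $z=1$ occurs exactly in the component corresponding to the vertex $0$.

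To shorten a clause $P\vee P'$, replace it by $(P\vee y)\wedge(\neg y\vee P')$ with a new variable $y$. Forgetting $y$ maps the new solutions onto the old ones with connected fibres. Every edge lifts, because its ends have a common true literal in $P$ or in $P'$. So the components do not change. We reach a 3-CNF formula and apply Theorem \ref{thmA}.
\end{proof}

\section{Complexity and multiplicities}

In this section we draw the consequences for the spaces (\ref{hom}).

\subsection{The existence problem}

\begin{theorem}\label{thmB}
For integral weights written in unary, the dimension of $(\ref{hom})$ can be computed in polynomial space. Deciding whether it is nonzero is $\PSPACE$-complete under polynomial time many-one reductions. This remains true within each of the series $A$, $B$, $C$, $D$, with $\lambda=0$, $\mu\in W\cdot0$, and all simple factors of the Levi subalgebra isomorphic to $\frsl(2)$.
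\end{theorem}
\begin{proof}
(1) {\it The upper bound.} We may assume that $\nu:=\lambda-\mu\in\bbN\Delta$. The height of $\nu$ is polynomial in the input size. Grade (\ref{pres}) by $\bbN\Delta$. Let $E:F_\nu\to\bigoplus_\alpha F_{\nu-\alpha}$ be the matrix of the operators $e_\alpha$ on words, given by the usual commutation rule. Let $R$ and $R'$ be the matrices whose columns are the multiples of the defining relations by words, spanning $\mathcal R_\nu$ and $\bigoplus_\alpha\mathcal R_{\nu-\alpha}$ respectively. The singular vectors of weight $\mu$ form a space of dimension
\[
\dim F_\nu-\rk(E\,|\,R')+\rk R'-\rk R.
\]
The rows and columns of these integer matrices are indexed by strings of polynomial length, and each entry is computable in polynomial time. The rank of an integer matrix $X$ can be read from the characteristic polynomial of $X^tX$. It is therefore computable in space polylogarithmic in the size of $X$ \cite{Be,Bor}. Recomputing entries when they are needed, we use polynomial space.

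(2) {\it Hardness.} Take a deterministic machine that decides a language in polynomial space, and an input. Encode configurations by strings in $\{0,1\}^h$, with $h$ polynomial. Let $f$ be the one step map, extended to fix halting configurations and invalid strings. Let $c_0$ be the initial configuration. The machine halts within $2^h-1$ steps.

Define a graph with vertices $(c,t)$, for $c\in\{0,1\}^h$ and $0\leq t<2^h$, and two more vertices {\it yes} and {\it no}. Join $(c,t)$ to $(f(c),t+1)$ for $t<2^h-1$. Join $(c,2^h-1)$ to {\it yes} if $c$ is accepting, and to {\it no} otherwise. So far the graph consists of two trees, containing {\it yes} and {\it no} respectively. Add an edge from $(c_0,0)$ to {\it yes}. Encode the vertices by binary strings of one length, and join all unused strings to {\it no}. The graph now has two components if the machine accepts, and one otherwise. A circuit for adjacency is computable in polynomial time. Proposition \ref{circuit} gives $w$ with $m(w)=1$ if the machine accepts, and $m(w)=0$ otherwise.

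This proves hardness for $\frsl(2\ell)$. The algebras of types $B_{2\ell}$, $C_{2\ell}$ and $D_{2\ell}$ have the Levi subalgebra $\frgl(2\ell)$, so Lemma \ref{levi} gives the other series.
\end{proof}

\begin{cor}\label{nocrit}
\begin{itemize}
\item[(i)] If the elements $w$ with $m(w)\neq0$ are characterized by certificates of polynomial length that can be checked in polynomial time, then $\NP=\PSPACE$. The same holds for those with $m(w)=0$.
\item[(ii)] If $m(w)\neq0$ can be decided in polynomial time with an oracle for the Kazhdan-Lusztig polynomials of symmetric groups, then $\PsP=\PSPACE$.
\end{itemize}
\end{cor}
\begin{proof}
Part (i) is immediate, as $\PSPACE$ is closed under complements. For (ii), let $x<y$ in a symmetric group. By \cite{KL}, $P_{x,y}$ is the part of degree less than $(l(y)-l(x))/2$ of $-\sum_{x<v\leq y}R_{x,v}P_{v,y}$. If $sy<y$, then $R_{x,y}$ equals $R_{sx,sy}$ when $sx<x$, and $(q-1)R_{x,sy}+qR_{sx,sy}$ otherwise. Expanding these recursions writes each coefficient of $P_{x,y}$ as a signed count of sequences of polynomial length, whose validity and sign are computable in polynomial time. So a $\#\mathrm P$ oracle can replace the given one.
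\end{proof}

\subsection{Multiplicities}

\begin{example}\label{triangle}
By (Y2), the diagram $[14][25][36]$ contains the simple modules $[12][45][36]$ and $[14][23][56]$. Let $M$ be the product of $k$ copies of it on disjoint clusters. It has $2^k$ nonisomorphic simple submodules, and each is a quotient of $M^\vee$. Proposition \ref{realize} with $D=M$ gives $m(w)\geq2^k$ for $\ell=6k$. For $k=1$ we obtain two independent singular vectors for $\frgl(12)$, with
\[
w\rho=(11,5,\,9,3,\,7,1,\,10,4,\,8,2,\,6,0).
\]
\end{example}

\begin{lemma}\label{transfer}
Let $\frg$ be a classical simple Lie algebra, and suppose that the Levi subalgebra of $\frp$ has more than $\ell$ simple factors. For each $w\in W^{\frp_\ell}$ there are $x,y\in W^\frp$ with $\dim\Hom_\frg(M_\frp(x\cdot0),M_\frp(y\cdot0))=m(w)$.
\end{lemma}
\begin{proof}
Outside type $A$, deleting the last node of the Dynkin diagram leaves type $A$ and removes at most one simple factor. By Lemma \ref{levi}, we may assume that $\frg=\frsl(N)$ and that $\frp$ has at least $\ell$ blocks of size at least two.

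The principal block of the parabolic category $\caO$ is equivalent to the category of perverse sheaves on the corresponding partial flag variety $X$ that are constructible for the orbits of a Borel subgroup. The generalized Verma modules correspond to the standard sheaves $j_!\bbC[\dim]$ of the Schubert cells \cite[\S3.5]{BGS}. Write the dimension jumps of the flags in $X$ as $n'_i+n''_i$, with $n'_i=2$ for $\ell$ indices and $n'_i=0$ for the others. Let $E\subset\bbC^N$ be the Borel-stable subspace of dimension $2\ell$.

Let $\iota:Z\to X$ be the locally closed set of flags that induce on $E$ a flag with jumps $n'_i$, and on $\bbC^N/E$ the Borel-stable flag with jumps $n''_i$. Intersection with $E$ maps $Z$ to the flag variety $X'$ of $\frp_\ell$. This map $\pi$ is a bundle of affine spaces, whose fibres are the orbits of the unipotent group $\Hom(\bbC^N/E,E)$. So the preimage of a Schubert cell is a Schubert cell. The functor $\iota_!\pi^*[\dim Z-\dim X']$ is fully faithful on constructible derived categories and takes standard sheaves to standard sheaves. This proves the lemma.
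\end{proof}

\begin{theorem}\label{thmC}
Every natural number equals $m(w)$ for some $\ell$ and $w$. If $\frg$ is simple and the Levi subalgebra of $\frp$ has $r$ simple factors, then there are $x,y\in W^\frp$ with $\dim\Hom_\frg(M_\frp(x\cdot0),M_\frp(y\cdot0))\geq2^{\lfloor(r-1)/6\rfloor}$.
\end{theorem}
\begin{proof}
To obtain the value $d$, apply Proposition \ref{circuit} to a graph with $d+1$ components. For the second assertion, take $x=y$ if $r\leq6$. If $r\geq7$, then $\frg$ is classical, and we combine Example \ref{triangle} with Lemma \ref{transfer}.
\end{proof}

\section{The proof of Lemma \ref{key}}

In this section we first build a functor that removes the closed composition factors at the bottom of a module and may add new ones at the top. For two coordinates, a second functor then removes the added factors. All values of the functors $\sZ_{p,q}$ are computed by Lemma \ref{move}.

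If $\mathcal L$ is a set of noncrossing diagrams on the clusters under consideration, we say that $M$ {\it contains $N$ with remainder $\mathcal L$} if $N$ embeds in $M$ and each composition factor of $M/N$ has the form $A'L$, with $L\in\mathcal L$ and $A'$ a noncrossing diagram on the other live points.

\subsection{Removing closed factors}

\begin{lemma}\label{twist}
Let $J=AH_h$ be a cube, with $h=2$ or $3$, and let $U$ be an upper set. Let $U_0$ consist of the $x\in U$ whose $h$ coordinates belonging to $H_h$ are all $0$, and put $U'=U\setminus U_0$. Let $p$ and $r$ be the first and last points of the cluster of $H_h$, let $q$ be a new point just before $r$, and put $\sK:=\sZ_{p,q}$. Then $\sR^{-1}\sK J(U)$ contains $J(U')$, with remainder the closed diagrams.
\end{lemma}
\begin{proof}
We compare $\sK$ with the auxiliary functor $\sK':=\sZ_{p,r}\sZ_{r,q}$, which is not used as part of a construction. On a diagram $A'D$ with $D$ on the cluster, $\sK'$ moves the end $r$ to $q$ and then the end $p$ to $r$. So it acts as a rotation, and $\sK'J(U)\simeq(\sR J)(U)$ by Lemma \ref{transport}.

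Since $p+1<q<r<r+1$, we have by (Y2) an exact sequence
\begin{equation}\label{ses}
0\to[p+1,r+1][q,r]\to[q,r+1][p+1,r]\to[p+1,q]\,\eps_r\to0.
\end{equation}
For any $M$, it gives a natural map
\[
\eps_r\,(\sZ_{r,q}M)\,[p+1,r]\subset M[q,r+1][p+1,r]\longrightarrow M[p+1,q]\,\eps_r.
\]
Cancelling $\eps_r$ and applying $\gamma_p$, we get a natural transformation $\eta:\sK'\to\sK$. By (\ref{ses}) and left exactness, there is an embedding
\begin{equation}\label{ker}
\eps_r\ker\eta_M\hookrightarrow\gamma_p(M[p+1,r+1][q,r]).
\end{equation}

Let $L$ be a composition factor of $J$. If $L$ is closed on the cluster, then $\sK L=0$, because $[p,r]$ does not cross $[p+1,q]$. Otherwise $L=L'[a,r][p,b]$ with $p<b<a<q<r$. Then $\sK L=L'[a,r][b,q]$ has the two composition factors
\begin{equation}\label{two}
\sK'L=L'[b,r][a,q]\qquad\text{and}\qquad L'[b,a][q,r].
\end{equation}
In this case the right side of (\ref{ker}) for $M=L$ is $L'[a,r][b,r+1][q,r]$, which is simple by (Y1). Apart from those of $L'$, its left ends are $a,b,q$. The corresponding left ends of the simple module $\eps_r\sK'L$ are $a,b,r$. So these two modules are not isomorphic, and $\eta_L$ is injective.

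Now take $M=J(U)$. The functor $\ker\eta$ is left exact, so all labels of $\ker\eta_M$ lie in $U_0$. On the other hand, $J(U_0)$ is a submodule of $M$ with $\sK J(U_0)=0$. By naturality, $\eta_M$ kills $\sK'J(U_0)$. Hence the image of $\eta_M$ is $(\sR J)(U')$.

By left exactness, the composition factors of $\sK M$, counted with multiplicity, are among those in (\ref{two}) for $L=J_x$, $x\in U'$. The image of $\eta_M$ uses up all factors of the first kind. So each factor of its cokernel has the chord $[q,r]$, which joins the last two points of the new cluster. The left exact functor $\sR^{-1}$ takes these factors to closed diagrams, and takes $(\sR J)(U')$ to $J(U')$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}\,{\rm(ii)}]
The functor $\sK$ replaces the last factor $[13]$ of $H_3$ by $[p_3,q]$. After $\sR^{-1}$, the labels $2,\ldots,7$ are as before, $q$ has label $8$, and the old point $p_8$ has label $1$. Thus $\sR^{-1}\sK H_3=C$. Lemma \ref{twist} with $J=H_3$ and $U=\{0,1\}^3$ gives the embedding. To obtain it on eight prescribed points, carry this out far to their left and then displace.

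For the last assertion, consider the left exact functor $\sZ_{p_8,\,p_1+1}$. The chord $[p_1+1,p_8+1]$ crosses $[18]$ but not $[38]$, the last factor of $C$. So this functor kills $AC$, and kills no simple module that is closed on the cluster.
\end{proof}

\subsection{Splitting a cluster}
Take a cluster $p_1<\cdots<p_6$. Choose a new point $v$ between $p_3$ and $p_4$, and new points $v'<q_4<q_5<q_6$ just after $p_6$. Define the left exact functors
\[
\sF:=\sZ_{p_6,q_6}\sZ_{p_5,q_5}\sZ_{p_4,q_4},\qquad\sS M:=\sF(M[v,v']).
\]
The functor $\sS$ consists of four steps and leaves two adjacent clusters of four points.

\begin{lemma}\label{split}
Let $D_1,D_2$ be diagrams on four points each, and let $A$ be a diagram on the points outside the cluster. Then
\[
\sS(A(D_1\#D_2))\simeq AD_1D_2,\qquad\sS(A[16][25][34])=0.
\]
\end{lemma}
\begin{proof}
We may omit $A$. In the notation for joins,
\[
(D_1\#D_2)[v,v']\simeq A_1A_2[b,b'][v,v']B_1B_2,\qquad b<v<b'<v'.
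\]
Apply (Y2) to the two middle chords. The submodule is the product of $D_1$ on $\{p_1,p_2,p_3,v\}$ and $\sR D_2$ on $\{p_4,p_5,p_6,v'\}$. On it $\sF$ performs three more rotations of the second cluster, which gives $D_1D_2$.

The quotient is the product of a diagram on $\{p_1,p_2,p_3,v'\}$ and a diagram on $\{v,p_4,p_5,p_6\}$. Its composition factors have the form $L[v,p_4][p_5,p_6]$ or $L[v,p_6][p_4,p_5]$. The first is killed by $\sZ_{p_4,q_4}$. The second is taken by $\sZ_{p_5,q_5}\sZ_{p_4,q_4}$ to $L[v,p_6][q_4,q_5]$, which is killed by $\sZ_{p_6,q_6}$. So $\sF$ kills the quotient, and the first formula follows.

By (Y2), the module $[16][25][34][v,v']$ has a submodule and a corresponding quotient
\[
[16][25][p_3,v][p_4,v']\qquad\text{and}\qquad[16][25][p_3,v'][v,p_4].
\]
The functor $\sZ_{p_4,q_4}$ kills the quotient. It takes the submodule to $[16][25][p_3,v][v',q_4]$, which is killed by $\sZ_{p_5,q_5}$.
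\end{proof}

\subsection{Proof of Lemma \ref{key}(i)}
Consider the two cubes on six points
\[
G:=\sR^{-1}(Q\#\bar Q)=[36][24][15],\qquad G':=\bar Q\#Q=[13][46][25].
\]
The definitions give $G_{00}=[16][25][34]$ and
\[
G_{1*}=G'_{1*}=[23][46][15],\qquad G_{*1}=G'_{*1}=[13][24][56].
\]
In particular, $G_x=G'_x$ for $x=10,01,11$. The module $G/G_{00}$ embeds in the fibre product of $G_{1*}$ and $G_{*1}$ over their common simple quotient $G_{11}$. Both have length three, so they are isomorphic. The same holds for $G'$. The maps to $G_{11}$ are unique up to scalars, which do not affect the fibre product. Therefore
\begin{equation}\label{GG}
G/G_{00}\simeq G'/G'_{00},\qquad\text{with the same labels}.
\end{equation}

Now start from $(AQQ)(U)$. At each stage below we use left exactness to follow the remainder, and Lemma \ref{transport} to follow the submodule. That lemma applies to $\sS$ by Lemma \ref{split}.

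(1) Join the two clusters and apply $\sR^{-1}\sK$. By Lemma \ref{twist}, the result contains $(AH_2)(U')$. The remainder consists of the two closed diagrams $[16][23][45]=Q_0\#Q_0$ and $[16][25][34]$.

(2) Apply $\sS$. By Lemma \ref{split}, the result contains $(AQQ)(U')$ with remainder $\{Q_0Q_0\}$.

(3) Rotate the second cluster, join the two clusters, and apply $\sR^{-1}$. The result contains $(AG)(U')$ with remainder $\{G_{00}\}=\{[16][25][34]\}$. The module $(AG)(U')$ is a quotient of $A(G/G_{00})$. By (\ref{GG}), it is isomorphic to $(AG')(U')$.

(4) Apply $\sS$ again. By Lemma \ref{split} it kills the remainder, so the result is exactly $(A\bar QQ)(U')$.

(5) Rotate the first cluster. This gives $(AQQ)(U')$.

The steps depend on neither $A$ nor $U$, and the proof is complete. \qed

\end{document}
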